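\documentclass[12pt]{article}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{conj}{Conjecture}
\newtheorem{cor}{Corollary}
\newtheorem{known}{Theorem}
\renewcommand{\theknown}{\Alph{known}}
\usepackage{amssymb}
\begin{document}
\title{Colouring graphs with few disjoint clique minors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that for every $k$ there is a number $f(k)$ such that every graph either contains $k$
vertex-disjoint $K_5$ minors or becomes $4$-colourable when at most $f(k)$ vertices are deleted.
This holds even though no bounded set of vertices need meet all the $K_5$ minors. The same is true
for $K_6$ minors and five colours. It follows that the graphs in a minor-closed class are
$4$-colourable up to a bounded number of vertices if and only if the class excludes a disjoint
union of copies of $K_5$. The special case of graphs on a fixed surface was asked by Albertson
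in 1981. We characterize the minor-closed classes with the corresponding property for every number
of colours up to six.
\end{abstract}

\section{Introduction}

A $c$-colouring of a graph gives each vertex one of $c$ colours so that adjacent vertices get
different colours. Let $\tau_c(G)$ be the least number of vertices whose deletion makes $G$
$c$-colourable, and call a class of graphs \emph{almost $c$-colourable} if $\tau_c$ is bounded on it.
By the four colour theorem~\cite{AH,RSST} and a theorem of Wagner~\cite{W}, graphs with no $K_5$ minor
are $4$-colourable. Robertson, Seymour and Thomas~\cite{RST} proved that graphs with no $K_6$ minor
are $5$-colourable. It is natural to ask whether these theorems are stable, that is, whether a graph
with few such minors is close to being colourable.

The best known question of this kind is due to Albertson~\cite{A}, who asked whether the graphs on
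a fixed surface are almost $4$-colourable; see also~\cite{AS,JT}. Berman and Paul~\cite{BP} showed
that they are almost $6$-colourable, and Thomassen's theorem on locally planar graphs~\cite{T}
reduces this to five colours. Nakamoto and Ozeki~\cite{NO} showed that, for graphs of large
representativity on an orientable surface, the fifth colour is needed only on an arbitrarily
small fraction of the vertices.

We consider the question for every minor-closed class. A class that contains arbitrarily many
disjoint copies of $K_5$ is not almost $4$-colourable, and we prove that this is the only
obstruction. Thus every graph has $k$ disjoint $K_5$ minors or satisfies $\tau_4(G) \le f(k)$.
The same holds for $K_6$ and five colours. For $t \le 4$, the analogous statement about $K_t$
follows from the Erd\H{o}s--P\'osa property of planar minors~\cite{RS5}, which gives a bounded set
meeting all $K_t$ minors. That property fails for every $t \ge 5$~\cite{RS5}. For example, a large
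grid in the projective plane has no two disjoint $K_5$ minors, but no small set meets them all.
Liu~\cite{L} recovered the property by letting the minors overlap. We keep the minors disjoint
and recover its consequence for colouring.

The proof is about extending precolourings. Diwan~\cite{D} called a colouring of a cycle safe if it
extends to every planar graph in which the cycle is induced, and suggested that for four colours one
should study sets of colourings instead. Both points of view are used here. We first show that,
apart from a bounded set of vertices, the graph consists of a graph on a surface and of pieces
to which every colouring of that graph extends. We then colour the graph on the surface by
working with sets of $4$-colourings of short cycles.

The first part starts from a structure theorem of Thilikos and Wiederrecht~\cite{TW}. The closest
structural results that we know are those of Robertson and Seymour~\cite{RSK} on graphs with few
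disjoint non-planar subgraphs, and of Paul, Protopapas, Thilikos and Wiederrecht~\cite{PPTW} on surfaces
as obstructions to the Erd\H{o}s--P\'osa property. The second part uses the recent computer-assisted
theorem of Inoue, Kawarabayashi, Miyashita, Mohar, Thomassen and Thorup~\cite{I} that planar
triangulations have linearly many reducible parts. The idea of treating many such parts at once by
random Kempe changes is also theirs.

\section{Main Result}

Graphs are finite and, unless stated otherwise, simple. For a set $A$ of vertices, $N(A)$ is the set
of vertices outside $A$ with a neighbour in $A$. We identify a component with its vertex set.
Genus means Euler genus. It does not increase under taking minors, and it is additive over components
and blocks. We refer to~\cite{MT} for these and other standard facts about surfaces.

Let $\nu_c(G)$ be the largest number of disjoint subgraphs of $G$, each having a minor that is not
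$c$-colourable. Then $G$ has a minor $H$ with $\tau_c(H) \ge \nu_c(G)$. So a minor-closed class can
be almost $c$-colourable only if $\nu_c$ is bounded on it. We believe that this is always sufficient.

\begin{conj}
\label{conj}
For every $c$ there is a function $f$ such that $\tau_c(G) \le f(\nu_c(G))$ for all graphs $G$.
\end{conj}

The \emph{shallow vortex grid} $V_h$ is the Cartesian product of a cycle of length $4h$ and a path
on $h$ vertices, together with the edges $v_{4i-3}v_{4i-1}$ and $v_{4i-2}v_{4i}$ for $1 \le i \le h$,
where $v_1,\ldots,v_{4h}$ is the first copy of the cycle. Our main result is the following.

\begin{theorem}
\label{main}
Conjecture~\ref{conj} holds for all $c \le 6$. For all $c$ and $h$, it holds for the graphs with
no $V_h$ minor.
\end{theorem}

The first statement is reduced to the second by the next lemma.

\begin{lemma}
\label{seven}
For every $k$ there is an $h$ such that $V_h$ has $k$ disjoint $K_7$ minors.
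\end{lemma}

\noindent {\bf Proof:} Suppose a graph is drawn in the plane so that each crossing involves two edges
and lies on the boundary of the outer region. Cutting out the crossings leaves a plane graph with four
consecutive loose ends on its outer face for each crossing. This plane graph is a minor of a large
cylindrical grid, with each group of loose ends rooted at some $v_{4i-3},\ldots,v_{4i}$. Hence the
original graph is a minor of some $V_h$.

Take three disjoint arcs of a circle. Along each arc draw two paths that cross each other many times,
so that they are alternately visible from inside, and join them by an edge between two consecutive
crossings. For each two consecutive arcs, draw four nested edges inside the circle that join both paths
of one arc to both paths of the other. Finally, join a central vertex to all six paths near the
middles of the arcs. This graph has a $K_7$ minor, and all crossings are on the outer region. The same
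holds for $k$ copies drawn side by side.
\hfill $\Box$

\medskip
We need two known results. A torso of a tree-decomposition is obtained from the subgraph induced by
a bag by making its intersection with each neighbouring bag a clique.

\begin{known}[Thilikos and Wiederrecht~\cite{TW}]
\label{vortex}
For every $h$ there is a $g$ such that each graph with no $V_h$ minor has a tree-decomposition in
which every torso has genus at most $g$ after at most $g$ vertices are deleted.
\end{known}

A \emph{haven of order} $\theta$ assigns to each set $S$ of at most $\theta$ vertices a component
$\beta(S)$ of $G-S$, so that $\beta(S') \subseteq \beta(S)$ whenever $S \subseteq S'$. It defines a
tangle of order $\lfloor\theta/3\rfloor$, in which the large side of a separation is the one containing
the component assigned to the separator. We state the second result for these tangles only.

\begin{known}[Marx, Seymour and Wollan~\cite{MSW}]
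\label{grid}
For every $n$ there is a $\theta$ with the following property. Let $\beta$ be a haven of order $\theta$
in $G$, and let $Z$ be a set of $n$ vertices that meets $\beta(S)$ whenever $|S| < n$. Then $G$ has an
$n \times n$ grid minor with branch sets $M_{x,y}$, $1 \le x,y \le n$, such that each $M_{x,1}$
contains a vertex of $Z$.
\end{known}

Fix a minor-closed class $\mathcal{P}$ that is closed under disjoint unions, and call a graph an
\emph{obstacle} if it is not in $\mathcal{P}$. For $W \subseteq V(G)$, the \emph{cells} of $W$ are the
components of $G-W$. The \emph{torso} of $W$ is obtained from $G[W]$ by making $N(C)$ a clique for
each cell $C$. Let $C^+$ be obtained from $G[C \cup N(C)]$ by making $N(C)$ a clique. We call the cell
\emph{safe} if $|N(C)| \le 3$ and $C^+ \in \mathcal{P}$.

\begin{theorem}
\label{structure}
For all $h$ and $k$ there is an $a$ with the following property. If $G$ has no $V_h$ minor and no $k$
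disjoint obstacles as subgraphs, then after deleting at most $a$ vertices it has a set $W$ whose torso
has genus at most $a$ and whose cells are all safe.
\end{theorem}

To prove this, fix $h$ and $k$, and take $g$ from Theorem~\ref{vortex}. A \emph{frame of order}
$\theta$ is a graph $G$ with no $k$ disjoint obstacles, together with a set $W \subseteq V(G)$,
such that the following hold.
\begin{enumerate}
\item
For each set $S$ of at most $\theta$ vertices, exactly one component $\beta(S)$ of $G-S$ is an obstacle.
\item
The torso of $W$ has genus at most $g$.
\item
Every cell of $W$ is in $\mathcal{P}$ and has at most four neighbours.
\end{enumerate}
Every connected obstacle in $G-S$ lies in $\beta(S)$, so $\beta$ is a haven. Also, $\beta(S)$ always
meets $W$. Deleting a set $X$ of at most $\theta$ vertices leaves a frame of order $\theta-|X|$.

The \emph{defect} $s$ of a frame is the largest number of neighbours of an unsafe cell, or $0$ if
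there is no such cell. A cell with no neighbours is safe, so $s=0$ exactly when all cells are safe.
A \emph{port} is a set $N(C)$ of size $s$, where $C$ is an unsafe cell. We say $S$ \emph{cuts off} a
set $Y$ if $\beta(S) \cap Y = \emptyset$. Let $\rho(Y)$ be the least size of a subset of $W$ that cuts
off $Y$, or $\infty$ if there is none. A set $Y \subseteq W$ is \emph{free} if $\rho(Y) = |Y|$. The
next three lemmas concern a frame of order $\theta$.

\begin{lemma}
\label{move}
Suppose $S$ cuts off $Y \subseteq W$, $|S| \le \theta/2$, and every cell that meets $S$ has at most
three neighbours. Then $\rho(Y) \le |S|$.
\end{lemma}

\noindent {\bf Proof:} Let $W_1 = W \cap \beta(S)$ and $W_2 = W \setminus (W_1 \cup S)$. Each cell
that meets $S$ has at most one neighbour in $W_1$ or at most one neighbour in $W_2$. Replace the
vertices of $S$ in this cell by that neighbour, or by nothing if it does not exist. This gives
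$S' \subseteq W$ with $|S'| \le |S|$ such that no path in $G-S'$ joins $W_1$ to $W_2$. Now
$\beta(S \cup S')$ contains a vertex of $W$, which must be in $W_1$. So $\beta(S')$ meets $W_1$ and
avoids $W_2$. Since $Y \subseteq W_2 \cup S'$, the set $S'$ cuts off $Y$.
\hfill $\Box$

\medskip
The next lemma is a form of the important separator argument of Marx~\cite{M}. A similar statement
about tangles is used in~\cite{LT}.

\begin{lemma}
\label{hit}
If $\rho(Y) \le p \le \theta/2$, there is a set $X(Y) \subseteq W$ of size at most $(p+1)^{p+1}$ such
that every $Y' \supseteq Y$ with $\rho(Y') \le p$ is cut off by a subset of $W$ of size $\rho(Y')$
having at least $\rho(Y)$ vertices in $X(Y)$.
\end{lemma}

\noindent {\bf Proof:} For each $Y$ with $\rho(Y) \le p$, choose $S_Y \subseteq W$ of size $\rho(Y)$
cutting off $Y$, with $B_Y = \beta(S_Y)$ as small as possible. Then $S_Y = N(B_Y)$.

We claim that $B_{Y'} \subseteq B_Y$ if $Y \subseteq Y'$. If a set $B$ induces an obstacle and
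$|N(B)| \le \theta$, then $\beta(N(B)) \subseteq B$. This applies to $B_Y \cup B_{Y'}$ and to
$B_Y \cap B_{Y'}$, since both contain $\beta(S_Y \cup S_{Y'})$ and have all their neighbours in
$S_Y \cup S_{Y'}$. The union avoids $Y$, so it has at least $|S_Y|$ neighbours. As $|N(\cdot)|$ is
submodular, the intersection has at most $|S_{Y'}|$ neighbours. The claim follows from the choice
of $S_{Y'}$.

For each $v \in S_Y$ choose a neighbour $v'$ in $B_Y$. The claim and the choice of $S_Y$ give
$\rho(Y \cup \{v'\}) > \rho(Y)$. Define recursively
\[
X(Y) = S_Y \cup \bigcup_{v \in S_Y} X(Y \cup \{v'\}),
\]
where $X(Y) = \emptyset$ if $\rho(Y) > p$. This set has the stated size. We show that
$|S_{Y'} \cap X(Y)| \ge \rho(Y)$ by downward induction on $\rho(Y)$. This is clear if
$S_Y \subseteq S_{Y'}$. Otherwise take $v \in S_Y \setminus S_{Y'}$. It is neither in $B_{Y'}$ nor
adjacent to it, so $v' \notin B_{Y'}$. Hence adding $v'$ to $Y'$ does not change $S_{Y'}$, and we apply
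induction to $Y \cup \{v'\} \subseteq Y' \cup \{v'\}$.
\hfill $\Box$

\begin{lemma}
\label{pack}
Let $m = g + 1 + (39k)^4$. If $s \ge 1$ and $\theta$ is large enough in terms of $m$, there are no $m$
disjoint ports whose union is free.
\end{lemma}

\noindent {\bf Proof:} Suppose $C_1,\ldots,C_m$ are unsafe cells whose neighbourhoods are disjoint
ports with a free union $Z$.

\noindent {\bf Case 1.} Suppose $s = 1$. Then the graphs $C_i^+$ are disjoint obstacles in $G$,
a contradiction.

\noindent {\bf Case 2.} Suppose $s = 4$. Since $Z$ is free, $N(\beta(Z)) = Z$. In the torso, the
non-empty set $\beta(Z) \cap W$ is therefore connected and has a neighbour of each vertex of $Z$.
Contracting it gives $m$ copies of $K_5$ with one common vertex. This graph has genus $m > g$,
a contradiction.

\noindent {\bf Case 3.} Suppose $s \in \{2,3\}$. All cells have at most three neighbours, so by
Lemma~\ref{move} no set of fewer than $|Z|$ vertices cuts off $Z$. Take the grid minor given by
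Theorem~\ref{grid}, and let $z_x$ be the vertex of $Z$ in $M_{x,1}$. If $z_x \notin N(C_i)$, then
$M_{x,1}$ avoids $C_i \cup N(C_i)$. The union $R$ of the branch sets $M_{x,y}$ with $y \ge 2$ is
connected, avoids $Z$, and has a neighbour in every $M_{x,1}$. So $R$ avoids all the cells $C_i$.
If $z_x \in N(C_i)$, then $M_{x,1} \setminus C_i$ is connected and has a neighbour in $M_{x,2}$.
Let $D_i$ be the union of $C_i$ and the sets $M_{x,1}$ with $z_x \in N(C_i)$. These are connected
sets, disjoint from each other and from $R$.

Let $x_1(i),\ldots,x_s(i)$ be the indices of the vertices in $N(C_i)$. By two applications of the
Erd\H{o}s--Szekeres theorem, there is a sequence of $39k$ of the cells along which each $x_e$ is
monotone. Divide it into $13k$ consecutive triples. Each triple gives $s$ intervals, the $e$-th being
spanned by its three values of $x_e$. For fixed $e$ these intervals are disjoint, so no integer lies
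in more than three intervals. Hence at most $6 \cdot 13k$ pairs of intervals intersect. By Tur\'an's
theorem, we can choose $k$ triples so that intervals of different chosen triples are disjoint.

Consider a chosen triple $C_i, C_j, C_l$, in this order. For each of its intervals take the
\emph{ladder} formed by the grid vertices $(x,y)$ with $x$ in the interval and $y \in \{2,3\}$. To the
union of these ladders add the two vertices obtained by contracting $D_i$ and $D_l$. Each ladder is
$2$-connected and is joined to both new vertices, and the $2s \ge 4$ vertices of attachment are
distinct. So the resulting minor is $2$-connected. Any two or three vertices of a $2$-connected graph
are the roots of a complete minor. Apply this to the vertices $(x_e(j),2)$, and enlarge their branch
sets by the sets $M_{x_e(j),1} \setminus C_j$. Together with $C_j$, this gives $C_j^+$ as a minor.
The $k$ chosen triples thus give $k$ disjoint obstacles, a contradiction.
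\hfill $\Box$

\medskip
\noindent {\bf Proof of Theorem~\ref{structure}:} We use induction on $k$. For $k=1$ take
$W = \emptyset$. Let $k > 1$ and let $\theta$ be large in terms of $g$ and $k$. Suppose that for some
set $S$ of at most $\theta$ vertices, the number of components of $G-S$ that are obstacles is not one.
There are fewer than $k$ such components, and none contains $k-1$ disjoint obstacles. We delete $S$
and apply induction to each of them. The other components are safe cells.

We may therefore assume that $G$ satisfies condition 1 in the definition of a frame. Take the
tree-decomposition in Theorem~\ref{vortex}. The intersection $S$ of two neighbouring bags is a clique
in a torso, so $|S| \le \theta$. Direct the corresponding edge of the tree towards the side containing
$\beta(S)$, and take a node with no outgoing edge. Every component left by deleting its bag is in
$\mathcal{P}$. Delete at most $g$ vertices of the bag so that its torso has genus at most $g$, and
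then delete a maximal collection of disjoint copies of $K_5$ in what is left of the torso. At most
$6g$ vertices are deleted, and the rest of the bag is the set $W$ of a frame. Its defect is at most
four. It is now enough to show that the defect $s \ge 1$ of a frame of large order can be reduced
by deleting a number of vertices bounded in terms of $g$ and $k$.

Let $Z$ be the union of a maximal collection of disjoint ports whose union is free. By
Lemma~\ref{pack}, $p = |Z|+s-1$ is less than $4m$. Let $X = Z \cup X(Z)$, with $X(Z)$ as in
Lemma~\ref{hit}. If a port $\Omega$ avoids $X$, then $\rho(Z \cup \Omega) \le p$. So in $G' = G-X$,
every such port is cut off by fewer than $s$ vertices of $W \setminus X$. From now on $\beta$ and $N$
refer to $G'$, while ports are those of the original frame.

Choose a minimal $W' \subseteq W \setminus X$ such that $(G',W')$ is a frame and each of its cells
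that meets $W$ has fewer than $s$ neighbours. The set $W \setminus X$ has these properties, so $W'$
exists. We claim that this frame has defect less than $s$. Otherwise it has an unsafe cell $C$ with at
least $s$ neighbours. Then $C$ avoids $W$, so it lies in a cell of the original frame, which must also
be unsafe. Hence $\Omega = N(C)$ is a port that avoids $X$. The cells that meet $W$ have at most three
neighbours, so Lemma~\ref{move} shows that $\Omega$ is cut off by fewer than $s$ vertices of $W'$.
Let $S$ be a smallest subset of $W'$ that cuts off $\Omega$.

The torso of $W'$ has $|S|$ disjoint paths from $\Omega$ to $S$. If not, by Menger's theorem a smaller
set $S' \subseteq W'$ meets all such paths in the torso, and hence in $G'$. The connected set
$\beta(S')$ meets $\beta(S)$, and every path from $\Omega$ to $\beta(S)$ meets $S$. So $\beta(S')$
avoids $\Omega$, contrary to the choice of $S$.

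Let $D$ be the component of $G'-S$ containing $C$. It contains the non-empty set
$\Omega \setminus S$, so $D \neq \beta(S)$ and $D \in \mathcal{P}$. The cells of $W' \setminus D$ are
$D$, which has fewer than $s$ neighbours, and the cells of $W'$ outside $D$. The paths found above lie
in $D \cup S$. Since $\Omega$ is a clique in the torso, contracting them makes $S$ a clique. So the
torso of $W' \setminus D$ is a minor of the torso of $W'$. This contradicts the minimality of $W'$.
\hfill $\Box$

\medskip
It remains to colour the torso. Until the proof of Theorem~\ref{main}, colourings use the colours
$1,2,3,4$, we write $\tau$ for $\tau_4$, and all surfaces have genus at most a fixed but arbitrary
number $g$.

A \emph{pairing} is one of the three involutions $\sigma$ of the colours with no fixed point. In a
coloured graph, the \emph{$\sigma$-chains} are the components of the two subgraphs induced by the orbits
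of $\sigma$. Applying $\sigma$ on any union of $\sigma$-chains gives another colouring with the same
$\sigma$-chains.

Let $U$ be a cyclically ordered finite set. A partition of $U$ is \emph{crossing} if some four elements
lie alternately in two different parts. A non-empty set $\mathcal{F}$ of maps from $U$ to the colours
is \emph{closed} if, for each $\phi \in \mathcal{F}$ and each pairing $\sigma$, there is a non-crossing
partition of $U$ such that $\phi$ maps each part into an orbit of $\sigma$, and applying $\sigma$ on any
union of parts gives a member of $\mathcal{F}$. A closed set is invariant under transpositions of the
colours, and hence under all permutations.

A \emph{patch} $(B,U)$ is a graph $B$ drawn in a closed disc, where $U$ is the cyclically ordered set of
vertices on the boundary. Edges with both ends in $U$ run along the boundary, and the other edges meet
it only at their ends. A patch is \emph{reducible} if every closed set of colourings of $B[U]$ has a
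member that extends to $B$. This is the classical notion of D-reducibility~\cite{RSST}, written for
vertex colourings. Parts 2 and 3 of the next lemma are essentially due to Birkhoff~\cite{B}.

\begin{lemma}
\label{patch}
Let $(B,U)$ be a patch.
\begin{enumerate}
\item
If it is reducible, so is the patch formed by any induced subgraph of $B$.
\item
If $|U| \le 3$, every colouring of $B[U]$ extends to $B$. If $|U| = 4$, the patch is reducible.
\item
If $B[U]$ is a $5$-cycle and the patch is not reducible, then a colouring of $B[U]$ extends to $B$
if and only if it uses three colours.
\end{enumerate}
\end{lemma}

\noindent {\bf Proof:} For part 1, let $\mathcal{F}'$ be a closed set of colourings of $B[U']$, where
$U' \subseteq U$. It is enough to show that the set of colourings of $B[U]$ whose restrictions are in
$\mathcal{F}'$ is closed. It is non-empty, since $B[U]$ has maximum degree at most two. Given a member
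and a pairing, take the partition of $U'$ for its restriction, and add the other vertices as
singletons. Then merge the parts of any two consecutive vertices whose colours are in the same orbit.
The partition remains non-crossing and has the required property.

For part 2, let $\phi$ be a colouring of $B[U]$. To \emph{tie} two vertices of $U$ is to identify them
outside the disc if they have the same colour in $\phi$, and to join them by an edge otherwise. This
creates no loop. Tie all consecutive pairs. If $|U| \le 3$, or if $|U|=4$ and two consecutive vertices
have the same colour, every colouring of the resulting planar graph agrees with $\phi$ on $U$ up to a
permutation. So $\phi$ extends by the four colour theorem. Otherwise let $U = \{u_1,u_2,u_3,u_4\}$ and
suppose $\phi$ is in a closed set. Some pairing $\sigma$ has the colours of $u_1,u_3$ in one orbit and
those of $u_2,u_4$ in the other. The corresponding partition has a singleton, say $\{u_2\}$. Applying
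$\sigma$ there gives a member $\phi'$ of the set. Now also tie $u_1$ and $u_3$. A colouring of this planar
graph agrees on $U$ with $\phi$ or $\phi'$ up to a permutation, so one of them extends.

For part 3, let the cycle be $u_1,\ldots,u_5$, with indices modulo 5. Up to permutations it has ten
colourings. Let $P_i$ be the one with three colours in which the colour of $u_i$ is not repeated, and
$Q_i$ the one with four colours in which $u_{i-1}$ and $u_{i+1}$ agree. Consider $P_1 = (3,1,2,1,2)$ and
$Q_3 = (3,1,4,1,2)$, and the pairing with orbits $\{1,3\}$ and $\{2,4\}$. In each case the partition
must have $\{u_3\}$ or $\{u_4\}$ as a part. By symmetry, every closed set satisfies
\[
P_i \Rightarrow P_{i+e} \mbox{ or } Q_{i+2e}, \qquad Q_{i+2e} \Rightarrow P_i \mbox{ or } Q_{i-e}
\qquad (e = \pm 1).
\]
The set $\mathcal{E}$ of colourings that extend to $B$ is closed, since chains in a disc do not cross.
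By the four colour theorem it meets each of the sets
\[
\{P_1,\ldots,P_5\}, \qquad \{Q_i, P_{i-2}, P_{i+2}\}, \qquad \{P_i, Q_i, Q_{i-2}, Q_{i+2}\}.
\]
To see this, respectively add a vertex adjacent to all of $U$, identify $u_{i-1}$ with $u_{i+1}$,
or join $u_i$ to $u_{i-2}$ and $u_{i+2}$.

Let $\mathcal{F}$ be a closed set disjoint from $\mathcal{E}$. If it contains some $P_i$, choose $i$
with $P_{i+1} \notin \mathcal{F}$. Then $Q_{i+2} \in \mathcal{F}$, and the second kind of set shows that
$P_{i-1} \notin \mathcal{F}$. The two implications now give $Q_{i-2}, Q_i \in \mathcal{F}$. So
$\mathcal{F}$ contains a set of the third kind, a contradiction. Thus $\mathcal{F}$ contains no $P_i$,
and by the second implication it contains every $Q_i$. Hence $\mathcal{E}$ contains no $Q_i$, and by
the first implication it contains every $P_i$.
\hfill $\Box$

\medskip
A patch $(B,U)$ \emph{occurs} in a graph $H$ drawn in a surface if there is a continuous map $\pi$ from
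its disc to the surface that takes $B$ homomorphically into $H$, and takes the open disc homeomorphically
onto an open set that avoids the image of the boundary and meets $H$ only in $\pi(B)$. Different
vertices of $U$ may have the same image.

A \emph{configuration} is a connected plane graph with triangular inner faces, with a prescribed degree
for each vertex. Its \emph{free completion} is the triangulated patch obtained by surrounding it with a
cycle so that these degrees are attained. If a triangulation contains a configuration as an induced
subgraph, with the same inner faces and the prescribed degrees, then the free completion occurs in it;
see~\cite[Section 2.1]{I} for the details.

\begin{known}[Inoue et al.\ {\cite[Corollary 3.4]{I}}]
\label{many}
There are constants $\delta > 0$ and $n_0$, and a finite set $\mathcal{D}$ of configurations with
reducible free completions, such that every triangulation of the sphere with $n \ge n_0$ vertices
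contains either $\delta n$ disjoint induced members of $\mathcal{D}$, or $\delta n$ disjoint obstructing
cycles. Here a cycle is obstructing if it has length at most four and a vertex on each side, or length
five and at least two vertices on each side.
\end{known}

As is well known, a single vertex of degree at least five is not D-reducible, so it is not in
$\mathcal{D}$. Fix $b \ge 8$ such that the free completions of the members of $\mathcal{D}$ have at
most $b$ vertices.

In a surface other than the sphere, a contractible cycle bounds a unique disc, whose interior we call
its \emph{inside}. If the three cycles formed by three internally disjoint paths with the same ends are
contractible, one of their discs is the union of the other two. Consequently, a $2$-connected graph
whose cycles are all contractible lies in the disc of one of them. Call a triangulation of a surface
other than the sphere \emph{$w$-tight} if all cycles of length at most $w$ are contractible, and no
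cycle of length at most four has a vertex inside.

\begin{lemma}
\label{find}
There is a $w \ge 5$, depending only on $g$, such that if $T$ is $w$-tight and no $5$-cycle of $T$ has
two or more vertices inside, then $T$ contains an induced member of $\mathcal{D}$.
\end{lemma}

\noindent {\bf Proof:} Let $\varepsilon > 0$ be small in terms of $\delta$ and $n_0$. By repeated use of
the separator theorem~\cite{AST}, there is an $r \ge 3$ such that any cubic graph of genus at most $g$
with $n$ vertices can be split into components of size at most $r$ by deleting at most $\varepsilon n$
edges. Put $w = r+2$, and apply this to the dual of $T$. For some component $A$, at most
$2\varepsilon|A|$ edges of the dual leave $A$. The triangles in $A$ form a $2$-connected subgraph of $T$
with at most $w$ vertices. So they lie in the disc $\Delta$ of a cycle $C$ of this subgraph, and
$|C| \le 2\varepsilon|A|$.

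Add a vertex adjacent to all of $C$ to the part of $T$ in $\Delta$. This gives a triangulation of the
sphere with $n' \ge |A|/2 \ge |C|/(4\varepsilon)$ vertices. Thus $n' \ge n_0$ and $\delta n' > |C|+1$.
By Theorem~\ref{many}, an induced member of $\mathcal{D}$ or an obstructing cycle lies inside $C$.
The hypotheses exclude the latter.
\hfill $\Box$

\medskip
We fix this $w$ and write tight for $w$-tight. Let $G$ be drawn in a surface $\Sigma$. For a connected
subgraph $H$, let $\Sigma_H$ be the surface obtained from a thin neighbourhood of $H$ by capping each
boundary curve with a disc. For disjoint connected subgraphs, the genera of these surfaces add up to at
most that of $\Sigma$. A \emph{step} is one of the following operations on a component $H$ of $G$.
\begin{enumerate}
\item
If $\Sigma_H$ is the sphere, delete $H$.
\item
Delete a set $Z$ of at most $w$ vertices of $H$ such that some non-contractible simple closed curve in
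$\Sigma_H$ avoids $H-Z$.
\item
Suppose a reducible patch $(B,U)$ with $U \neq V(B)$ occurs in $H$, drawn in $\Sigma_H$. Suppose also
that $|U| \le 3$, or that $U$ lies in a connected subgraph $J$ of $B$ with at most $b$ vertices. Delete
$\pi(V(B) \setminus U)$.
\end{enumerate}
Outside the plane, a step of the third kind may decrease $\tau$. The next lemma shows that the total
decrease is bounded, however many steps are taken.

\begin{lemma}
\label{lift}
There is a number $q$, depending only on $g$, such that if $G'$ is obtained from $G$ by a sequence of
steps, then $\tau(G) \le \tau(G') + q$.
\end{lemma}

\noindent {\bf Proof:} Let $G = G_0, G_1, \ldots, G_n = G'$ be the sequence, where step $j$ produces
$G_j$. Give a component $H$ the weight $\max(0,2\gamma-1)$, where $\gamma$ is the genus of $\Sigma_H$.
The total weight is at most $2g$ and never increases. Cutting along a non-contractible curve either
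reduces the genus or splits it into two positive parts. So each step of the second kind decreases the
weight, and there are at most $2g$ such steps.

We undo the steps in reverse order. We construct sets $X_n \subseteq \cdots \subseteq X_0$ with
$X_j \subseteq V(G_j)$, and colourable graphs $F_j \subseteq G_j$ given by
\[
F_n = G_n - X_n, \qquad F_{j-1} = F_j \cup (G_{j-1} - X_{j-1}).
\]
Start with $|X_n| = \tau(G')$. If step $j$ is of the first kind, let $X_{j-1} = X_j$. If it is of the
second kind, let $X_{j-1} = X_j \cup Z$. If it is of the third kind, let $X_{j-1} = X_j$ provided this
makes $F_{j-1}$ colourable. Otherwise call $j$ \emph{stuck}. In that case $|U| \ge 4$ by
Lemma~\ref{patch}, and we put $J_j = \pi(J)$ and $X_{j-1} = X_j \cup V(J_j)$. Then $F_{j-1}$ is the
disjoint union of $F_j$ and a planar graph, so it is colourable. Since $G - X_0 \subseteq F_0$, it is
enough to bound the number of stuck steps.

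For a stuck step $j$, let $U_j$ be the set of vertices $u \in U$ with $\pi(u) \notin X_j$. A colouring
$\phi$ of $F_0$ gives a colouring $\phi \circ \pi$ of $B[U_j]$, its \emph{trace}. No trace extends to
$B - (U \setminus U_j)$, for otherwise $j$ would not be stuck. By part 1 of Lemma~\ref{patch}, the set of
traces has no closed subset. We say $(\phi,\sigma)$ \emph{crosses at} $j$ if the $\sigma$-chains of $F_0$
induce a crossing partition of $U_j$. We count these crossings in two ways.

First fix $j$. List the traces as $\psi_1,\ldots,\psi_M$, where $M \le 4^b$, so that $\psi_i$ and some
pairing $\sigma_i$ show that $\{\psi_i,\ldots,\psi_M\}$ is not closed. Let $N_i$ be the number of
colourings of $F_0$ with trace among $\psi_1,\ldots,\psi_i$. Let $x_i$ be the number of colourings $\phi$
with trace $\psi_i$ such that $(\phi,\sigma_i)$ crosses at $j$. Any other colouring with trace $\psi_i$
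can be given an earlier trace by applying $\sigma_i$ on some chains that meet $\pi(U_j)$. The new
colouring determines the old one, since its trace shows which chains were changed. Hence
$N_i - N_{i-1} \le x_i + N_{i-1}$, which gives $N_M \le 2^M \sum_i x_i$. So a fraction at least
$2^{-4^b}$ of all colourings of $F_0$ cross at $j$ for some pairing.

We next draw in $\Sigma$, for each stuck $j$, a star $Y_j$ with one leg ending at $\pi(u)$ for each
$u \in U_j$. Since $J$ is connected, the disc of the patch contains a star arbitrarily close to $J$ whose
legs end at $U_j$, and which otherwise lies in the open disc. The legs leave its centre in the cyclic
order of $U_j$. Let $Y_j$ be its image. It is close to $J_j$, so we can regard it as lying in $\Sigma$,
and it meets $G_j$ only in $\pi(U_j)$. Choose the stars in increasing order of $j$. We have
$J_j \subseteq G_{j-1}$ and $V(J_j) \subseteq X_{j-1}$. So $J_j$ avoids every $Y_i$ with $i < j$, and also
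every vertex and closed edge of $F_0$ that does not belong to $F_j$. Taking $Y_j$ close enough to $J_j$,
we get disjoint stars that meet $F_0$ only at the ends of their legs.

Now fix $(\phi,\sigma)$. If it crosses at $j$, there are closed curves $\alpha_j$ and $\alpha_j'$ that
cross at the centre of $Y_j$ and are otherwise disjoint. Each consists of two legs and a path in a chain,
and the two chains are different. Divide the chains into two classes so that, for at least half of these
$j$, the two chains are in different classes. For those $j$, let $\alpha_j$ be the curve using the first
class. Then $\alpha_i$ and $\alpha_j'$ are disjoint when $i \neq j$. Intersection numbers modulo 2 show
that these curves $\alpha_j$ are linearly independent in $H_1(\Sigma;\mathbb{Z}_2)$, which has dimension
at most $g$. So $(\phi,\sigma)$ crosses at no more than $2g$ steps.

Averaging over all colourings of $F_0$, we see that at most $6g \cdot 2^{4^b}$ steps are stuck.
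We may take $q = 2gw + 6gb \cdot 2^{4^b}$.
\hfill $\Box$

\medskip
Let $H$ be a component to which no step applies. Then $\Sigma_H$ is not the sphere, so $H$ is not a tree,
and its faces in $\Sigma_H$ of length at most four are bounded by cycles. Add a diagonal in each face of
length four. In each longer face add a new vertex, called a \emph{hub}, joined to all corners of the face.
Call the result $T(H)$. It has no loops and its faces are triangles, although it might have parallel edges.

\begin{lemma}
\label{terminal}
The graph $T(H)$ is a simple tight triangulation, and no $5$-cycle through a hub has a vertex inside.
\end{lemma}

\noindent {\bf Proof:} A non-contractible cycle of length at most $w$ would give a step of the second
kind. An innermost cycle of length two would have a vertex inside. So if the lemma fails, there is a cycle
$C$ with a vertex inside that has length at most four, or has length five and contains a hub. Choose $C$
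as short as possible, and then with a minimal disc. No edge inside $C$ has both ends on $C$.

Some vertex of $H$ is inside $C$. Otherwise a hub is inside $C$, and the boundary of its face consists of
at least five distinct edges of $H$ on $C$, which is impossible. The part of $H$ in the disc is a patch
with $|U| \le 4$, so it is reducible by Lemma~\ref{patch}. If $|U| = 4$, then $U$ is spanned by a path in
$C$ whose edges are edges of $H$ or diagonals. Replacing each diagonal by the other two edges of the
triangle inside $C$ that contains it gives a connected subgraph $J$ with at most eight vertices. So a step
of the third kind applies, a contradiction.
\hfill $\Box$

\begin{lemma}
\label{surface}
Every graph $G$ of genus at most $g$ satisfies $\tau(G) \le (g+1)q$.
\end{lemma}

\noindent {\bf Proof:} It is enough to prove that $\tau(G) \le q$ for tight triangulations. Indeed, if we
apply steps to an arbitrary graph for as long as possible, at most $g$ components remain. Each is a
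subgraph of a tight triangulation by Lemma~\ref{terminal}, and Lemma~\ref{lift} gives the bound.

Suppose $G$ is a tight triangulation of $\Sigma$ with $\tau(G) > q$ and with as few vertices as possible.
Apply steps for as long as possible. By Lemma~\ref{lift} some component $H$ remains, and it is an induced
subgraph of $G$. Let $T = T(H)$. Since $H$ is connected, a disc bounded in $\Sigma$ by a cycle of $H$ is
also the disc of that cycle in $\Sigma_H$. Every $4$-cycle of $G$ has a chord inside. So $H$ has no face
of length four in $\Sigma_H$, and $T$ has no diagonals.

\noindent {\bf Case 1.} Suppose no $5$-cycle of $T$ has two or more vertices inside. By Lemma~\ref{find},
$T$ contains an induced member of $\mathcal{D}$. Hubs are pairwise non-adjacent and have degree at least
five, so this configuration contains a vertex of $H$. Delete from its free completion the vertices that
are mapped to hubs. The resulting patch occurs in $H$ and is reducible by Lemma~\ref{patch}. It is
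connected, since the deleted vertices are pairwise non-adjacent and the neighbours of each are spanned by
a path. So a step of the third kind applies, a contradiction.

\noindent {\bf Case 2.} Suppose a $5$-cycle $C$ of $T$ has at least two vertices inside, and let $\Delta$
be its disc. By Lemma~\ref{terminal}, $C$ is a cycle of $H$. It is induced, since a chord would form two
shorter cycles with no vertices inside. Some vertex of $H$ is inside $C$, since otherwise $C$ bounds a
face of $H$. At least two vertices of $G$ are inside $C$, since otherwise the part of $T$ in $\Delta$ is
a wheel. As no step applies, the part of $H$ in $\Delta$ is not reducible, and hence neither is the part
of $G$. By Lemma~\ref{patch}, every colouring of $C$ with three colours extends to the part of $G$ in
$\Delta$.

Let $G^*$ be obtained from $G$ by replacing the inside of $C$ with one vertex $z$ adjacent to all of $C$.
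We claim that $\tau(G^*) \ge \tau(G)$. Take a colouring of $G^* - X$ with $|X| = \tau(G^*)$. If
$z \in X$, all four colours appear on $C$, and one appears only once. We can give this colour to $z$ and
put its vertex in $X$ instead. So assume $z \notin X$. Give the vertices of $C$ in $X$ temporary colours
so that $C$ is properly coloured without the colour of $z$. This colouring extends into $\Delta$, so
$G-X$ is colourable, proving the claim.

A cycle through $z$ can be rerouted along $C$ to a homotopic closed walk that is no longer. So all cycles
of $G^*$ of length at most $w$ are contractible. By the minimality of $G$, some cycle $C^*$ of $G^*$ of
length at most four has a vertex inside. Since $G$ is tight, $C^*$ contains $z$. The two neighbours of $z$
on $C^*$ are not adjacent, and the fourth vertex of $C^*$ is not on $C$, since otherwise $C^*$ bounds one
face or two adjacent faces. We may thus write $C = v_1v_2v_3v_4v_5$ and $C^* = zv_1xv_3$, with $x$ outside
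$\Delta$. The $4$-cycle $v_1v_2v_3x$ of $G$ has a chord inside, which must be $v_2x$. So $v_1v_2x$ and
$v_2v_3x$ are faces of $G$, and $x$ is the only neighbour of $v_2$ outside $\Delta$.

\noindent {\bf Case 2.1} Suppose $x$ is in $H$. The cycle $v_1xv_3v_4v_5$ bounds a patch of $H$ with $v_2$
inside. Its colouring $(1,4,1,2,3)$ extends to this patch, since giving $v_2$ the colour 2 leaves three
colours on $C$. By part 3 of Lemma~\ref{patch} the patch is reducible. So a step applies, a contradiction.

\noindent {\bf Case 2.2} Suppose $x$ is not in $H$. Then $v_1v_2$ and $v_2v_3$ are consecutive on a face
of $H$ outside $\Delta$. This face is not a triangle, so it contains a hub $y$. The cycle
$v_1yv_3v_4v_5$ has $v_2$ inside, contrary to Lemma~\ref{terminal}.
\hfill $\Box$

\medskip
\noindent {\bf Proof of Theorem~\ref{main}:} Let $\nu_c(G) < k$. If $c \le 3$, then $K_{c+1}$ is planar
and $G$ has no $k$ disjoint $K_{c+1}$ minors. By~\cite{RS5}, deleting a bounded number of vertices leaves
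a graph with no $K_{c+1}$ minor. Every subgraph of such a graph has a vertex of degree less than $c$, so
it is $c$-colourable.

Let $c \ge 4$. If $c \le 6$, then $G$ has no $k$ disjoint $K_7$ minors, so by Lemma~\ref{seven} it has no
$V_h$ minor for some $h$ depending on $k$. It is therefore enough to prove the second statement. Apply
Theorem~\ref{structure}, with $\mathcal{P}$ the class of graphs all of whose minors are $c$-colourable.
After deleting at most $a$ vertices, we get a set $W$ whose torso has genus at most $a$ and whose cells
are safe. By Lemma~\ref{surface}, the torso has a $4$-colouring after deleting a set $X$ of size bounded
in terms of $a$. For each cell $C$, the graph $C^+$ has a $c$-colouring. The set $N(C) \setminus X$ is a
clique both in the torso and in $C^+$, so the two colourings agree on it after a permutation of the
colours of $C^+$. Hence the colouring extends to every cell, and $\tau_c(G) \le a + |X|$.
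\hfill $\Box$

\begin{cor}
\label{clique}
For every $k$ there is an $f(k)$ such that, for $2 \le t \le 6$, every graph has $k$ disjoint $K_t$ minors
or a set of at most $f(k)$ vertices whose deletion makes it $(t-1)$-colourable.
\end{cor}

\noindent {\bf Proof:} For these $t$, a graph that is not $(t-1)$-colourable has a $K_t$
minor~\cite{W,RST}. So $\nu_{t-1}(G)$ is the largest number of disjoint $K_t$ minors in $G$.
\hfill $\Box$

\begin{cor}
\label{classes}
Let $c \le 6$. A minor-closed class is almost $c$-colourable if and only if there is no graph $H$ of
chromatic number greater than $c$ such that the class contains every disjoint union of copies of $H$.
If $c \le 5$, it is enough to consider $H = K_{c+1}$.
\end{cor}

\noindent {\bf Proof:} The condition is clearly necessary. If $\tau_c$ is unbounded on the class, then so
is $\nu_c$ by Theorem~\ref{main}. By the graph minor theorem~\cite{RS20}, only finitely many graphs are
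minor-minimal subject to not being $c$-colourable. So the class contains arbitrarily many disjoint copies
of one of them. For $c \le 5$ the only such graph is $K_{c+1}$.
\hfill $\Box$

\section{Remarks}

We have not proved Conjecture~\ref{conj} for $c \ge 7$. By Theorem~\ref{main}, a sequence of
counterexamples would have to contain arbitrarily large shallow vortex grids as minors. The difficulty is
that Kempe chains can cross many times in a vortex, so the count in Lemma~\ref{lift} does not apply.

The function $f$ given by our proof is very large. For $t=5$ it must grow at least as fast as a constant
times $k \log k$. There are graphs on $n$ vertices with girth $\Omega(\log n)$ and no independent set of
size $n/5$, and these have $\tau_4 \ge n/5$ but only $O(n/\log n)$ disjoint cycles. It would be
interesting to know whether $k \log k$ is the right order, as it is in the Erd\H{o}s--P\'osa theorem
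for cycles.

\end{document}
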